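\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{sublem}[thm]{Sublemma}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ha}{\hat\alpha}
\newcommand{\hb}{\hat\beta}
\newcommand{\wsim}{\mathrel{\text{``$\sim$''}}}

\title[Billiards in Scalene Triangles]{Billiards in scalene triangles and the classification of lattice triangles}
\author{Claude}
\date{Autonomous unpublished manuscript}
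\subjclass[2010]{32G15, 37D40, 14H15}

\begin{document}

\begin{abstract}
We show that, apart from the Vorobets--Ward family and finitely many others, every rational triangle that is neither right nor isosceles has an unfolding whose $\mathrm{GL}(2,\bR)$ orbit closure is as large as possible. With Apisa's work on right and isosceles triangles, this gives the orbit closure, and the weak asymptotics of the number of periodic billiard trajectories, for all but finitely many rational triangles. We also prove Hooper's conjecture that the known list of obtuse lattice triangles is complete. This finishes the classification of lattice triangles.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A triangle is \emph{rational} if its angles are $\left(\frac an,\frac bn,\frac cn\right)\pi$ for positive integers $a\le b\le c$ with $\gcd(a,b,c)=1$ and $n=a+b+c$. We then write $P=(a,b,c)$. Gluing $2n$ reflected copies of $P$ gives a translation surface $(X,\omega)$, the \emph{unfolding} of $P$, on which billiard trajectories become straight lines. Apisa \cite{Ap} found the $\mathrm{GL}(2,\bR)$ orbit closure of the unfolding of every rational right or isosceles triangle and used it to count periodic trajectories. Our goal is to do the same for the other triangles.

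Let $N_P(L)$ count the bands of periodic trajectories in $P$ of length at most $L$. As in \cite{Ap}, we write $N_P(L)\wsim CL^2$ if
\[\lim_{L\to\infty}\frac1L\int_0^L N_P(e^t)e^{-2t}\,dt=C.\]
The \emph{partial unfolding} $Y$ of $P$ is $(X,\omega)$ if $n$ is odd. If $n$ is even, it is the half-translation surface obtained by dividing $(X,\omega)$ by its rotation through $\pi$. We mark all points of $Y$ that come from vertices of $P$ and let $\cQ_P$ be the component of the stratum containing $Y$. Its Siegel--Veech constant is normalized so that almost every unit area surface in $\cQ_P$ has asymptotically $c_{cyl}(\cQ_P)\pi L^2$ cylinders of circumference at most $L$. Set $N=n/\gcd(n,2)$.

Call a rational triangle \emph{ordinary} if it is not right, not isosceles, and not one of the Vorobets--Ward triangles $(1,2,n-3)$ with $n$ even. Our main theorem is the following.

\begin{thm}\label{T:Counting}
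For all but finitely many ordinary triangles $P$,
\[N_P(L)\wsim\frac{\pi\,c_{cyl}(\cQ_P)}{4N^2}\,\frac{L^2}{\mathrm{area}(P)}.\]
\end{thm}

For example, suppose that $n$ is odd and $abc$ is even. Then $\cQ_P$ is a connected stratum of Abelian differentials of dimension $n+1$. Vorobets' formula \cite{Vo2} gives $c_{cyl}=n\,c_{area}$, and $c_{area}\to\frac12$ by Aggarwal \cite{Ag}. So the coefficient of $L^2/\mathrm{area}(P)$ is $(1+o(1))\frac{\pi}{8n}$. By contrast, the coefficients for right and isosceles triangles in \cite[Theorem 1.1]{Ap} are bounded away from zero.

\subsection{The orbit closures of the unfoldings of rational triangles}

Theorem \ref{T:Counting} is deduced from the following.

\begin{thm}\label{T:Dense}
There is an $n_0$ such that the partial unfolding of every ordinary triangle $P$ with $n\ge n_0$ has dense $\mathrm{GL}(2,\bR)$ orbit in $\cQ_P$.
\end{thm}

The Vorobets--Ward triangles unfold to Veech surfaces \cite{Vo1,Wa}. Together with \cite{Ap}, Theorem \ref{T:Dense} therefore determines the orbit closure of the unfolding of all but finitely many rational triangles.

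Delecroix and R\"uth \cite[Section 4]{DR} studied all triangles with $n\le58$ by computer. They found nine ordinary triangles whose orbit is not dense, all with $n\le20$, and conjectured that there are no others. Theorem \ref{T:Dense} proves their conjecture up to a finite set. We do not prove the full conjecture, and our argument does not supply a value of $n_0$.

\subsection{Lattice triangles}

A triangle is a \emph{lattice triangle} if its unfolding is a Veech surface. For this question we leave no finite set undecided.

\begin{thm}\label{T:Lattice}
An obtuse rational triangle is a lattice triangle if and only if it is $(1,1,n-2)$, or $(1,2,n-3)$ with $n$ even, or $(1,4,7)$.
\end{thm}

This was conjectured by Hooper \cite{Ho}. The acute and right lattice triangles were classified by Kenyon--Smillie \cite{KS} and Puchta \cite{Pu}, so all lattice triangles are now known. We quote two computer-assisted results in the proof of Theorem \ref{T:Lattice}: \cite{LNZ} for obtuse angles of at least $135^\circ$, and \cite{DR} for $n\le58$. Theorems \ref{T:Counting} and \ref{T:Dense} use neither.

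\subsection{Outline of the proof of Theorems \ref{T:Dense} and \ref{T:Lattice}}

The unfolding has a symmetry of order $n$, so the tangent space to its orbit closure is described by a set of residues modulo $n$ (Section \ref{S:Eigenforms}). In Section \ref{S:Variation} we prove two rules that force residues into this set. The first extends a criterion of Mirzakhani--Wright to all tangent directions and to relative cohomology. The second is the main new tool. It computes derivatives of the period matrix of arbitrary order, and it applies when the first derivative vanishes.

In Section \ref{S:Lattice} we apply these rules to a residue chosen to be extremal at one vertex. This reduces Theorem \ref{T:Lattice} to three families, which are excluded using the same rules and the cylinders constructed in Section \ref{S:Cylinders}.

In Section \ref{S:Growth} we show that the orbit closure of an ordinary triangle has rank $n^{1-o(1)}$. In Section \ref{S:Dense} we show that a set of residues this large is almost invariant under a large subgroup, and deduce that it is as large as possible.

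\subsection{History}

\subsubsection*{Orbit closures of unfoldings}
Mirzakhani and Wright \cite{MW} found the first infinite families of triangles with dense orbit. They combined the work of M\"oller, Wright and Filip on the Hodge bundle with the Ahlfors--Rauch variational formula, in a way that goes back to McMullen. We work in their framework throughout. Apisa \cite{Ap} treated right and isosceles triangles by classifying higher rank orbit closures in certain hyperelliptic loci. The unfoldings of ordinary triangles lie in strata where no such classification is available, and we do not use one.

\subsubsection*{Lattice triangles}
The examples in Theorem \ref{T:Lattice} are due to Veech \cite{Ve}, Vorobets \cite{Vo1} and Ward \cite{Wa}, and Hooper \cite{Ho}. Larsen, Norton and Zykoski \cite{LNZ} proved Hooper's conjecture for obtuse angles of at least $135^\circ$, and outside a few infinite families for angles above $120^\circ$. They also identified the kinds of triangles on which the Mirzakhani--Wright criterion fails. These reappear in Lemma \ref{L:Families} and Sublemma \ref{SL:Special}. Angdinata, Chen, Ono, Thorner, Zhang and Zhang \cite{ACO} showed that at most a proportion $n^{-1+o(1)}$ of the obtuse triangles with denominator $n$ are lattice triangles.

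\section{Eigenforms on the unfolding}\label{S:Eigenforms}

The setup in this section follows \cite[Sections 6--7]{MW}. Put
\[\theta=(\theta_1,\theta_2,\theta_3)=(\alpha,\beta,\gamma)=(a,b,c)/n.\]
Let $m_i$ be the denominator of $\theta_i$ and let $g_i=n/m_i$. The $g_i$ are pairwise coprime. Let $U=(\bZ/n)^\times$, and let $\{t\}$ denote the fractional part of $t$.

The surface $X$ is the cyclic cover of the $z$-sphere, of degree $n$, on which $z^\alpha(1-z)^\beta$ is single valued. Let $T$ be the deck transformation that multiplies this function by $\zeta=\exp(2\pi i/n)$. We call $z=0,1,\infty$ the vertices $1,2,3$. Their preimage $\Sigma$ is always marked. Define
\[\Lambda=\{x\in\bR^3: x_1+x_2+x_3=1,\ x\equiv\ell\theta \bmod\bZ^3\text{ for some }\ell\in\bZ/n\}.\]
The residue $\ell=\ell(x)$ is unique. For $x\in\Lambda$, the form
\[\omega_x=z^{x_1-1}(1-z)^{x_2-1}\,dz\]
is meromorphic on $X$ and satisfies $T^*\omega_x=\zeta^{\ell(x)}\omega_x$. It has order $m_ix_i-1$ at each of the $g_i$ points above vertex $i$. Up to scale, $\omega=\omega_\theta$.

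Let $\Delta$ (resp.\ $\overline\Delta$) be the set of $x\in\Lambda$ with positive (resp.\ nonnegative) coordinates. The forms $\omega_x$ with $x\in\Delta$ are a basis of the holomorphic forms. Those with $x\in\overline\Delta$ are \emph{logarithmic}, i.e.\ they have at most simple poles, all in $\Sigma$.

Set $\Phi=\ell(\Delta)$. For $s\in\Phi$ let $x(s)=(\{s\theta_i\})_i$ be the corresponding point of $\Delta$. Call a residue $\ell$ \emph{absolute} if no $\ell\theta_i$ is an integer. The absolute residues form the disjoint union of $\Phi$ and $-\Phi$, and they include $U$. Every residue outside $-\Phi$ lies in $\ell(\overline\Delta)$.

If $\ell(x)$ is absolute, then $\omega_x$ has no residues. Its period over a lift of the Pochhammer contour is a nonzero multiple of the Beta value $B(x_1,x_2)\neq0$. Hence
\begin{equation}\label{E:Nonzero}
[\omega_x]\ne0\text{ in }H^1(X;\bC)\quad\text{whenever $\ell(x)$ is absolute.}
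\end{equation}

Let $E_\ell$ be the $\zeta^\ell$-eigenspace of $T$ in $H^1(X,\Sigma;\bC)$. Since $T$ freely permutes the $3n$ edges and the $2n$ triangles of the unfolding, $\dim E_\ell=1$ for $\ell\ne0$. If $\ell$ is absolute, $E_\ell$ injects into $H^1(X;\bC)$. If $\ell\neq0$ and $\ell\theta_i\in\bZ$, then $E_\ell$ is spanned by the coboundary of a nonconstant function on the points above vertex $i$. The dual of $H^1(X,\Sigma)$ is $H^1(X-\Sigma)$, and $[\omega_x]$ annihilates $E_\ell$ unless $\ell=-\ell(x)$.

Let $\cM$ be the orbit closure of $(X,\omega,\Sigma)$. We use the following known results.

\begin{thm}\label{T:Background}\leavevmode
\begin{enumerate}
\item \cite{EM,EMM,Wr1} In period coordinates near $(X,\omega)$, $\cM$ is an open subset of a subspace $V\subseteq H^1(X,\Sigma;\bC)$ defined over a real number field. It is $T$-invariant \cite[Lemma 7.7]{MW}.
\item \cite[Theorem 1.5]{Wr1} The images in $H^1(X;\bC)$ of two Galois conjugates of $V$ are equal or meet only in $0$.
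\item \cite{Fi1}, \cite[Section 4]{Fi2} Let $V'$ be a Galois conjugate of $V$. On every nearby surface in $\cM$, the space of holomorphic forms with relative class in $V'$ has half the dimension of the image of $V'$ in absolute cohomology.
\end{enumerate}
\end{thm}

Marked points are permitted here, since one may pass to a cover branched over all of $\Sigma$. The logarithmic forms are the annihilator of the holomorphic forms. So (3) implies that each of the following is a holomorphic vector bundle over a neighborhood of $(X,\omega)$ in $\cM$: the holomorphic forms with class in $V'$, the logarithmic forms annihilating $V'$, and the holomorphic forms annihilating $V'$.

Define
\[S=\{\ell\ne0:E_\ell\subseteq V\},\qquad A=S\cap(\Phi\cup-\Phi),\qquad H=A\cap U.\]
These sets contain $1$ and are symmetric under negation, and $\cM$ has rank $|A|/2$. For $u\in U$, let $V_u$ be a conjugate of $V$ by an automorphism sending $\zeta$ to $\zeta^u$. For $\ell\neq0$, it contains $E_\ell$ if and only if $\ell\in uS$. By (2), $uA$ is equal to $A$ or disjoint from it. Therefore
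\begin{equation}\label{E:Stabilizer}
H=\{u\in U:uA\cap A\neq\emptyset\}=\{u\in U:uA=A\},\qquad [U:H]\le n/|A|.
\end{equation}

\section{Variational formulas}\label{S:Variation}

The main results of this section are the following two propositions. The criterion of Mirzakhani--Wright \cite[Section 7]{MW} is the case of the first in which $r=1$ and $t\in\Phi$.

\begin{prop}\label{P:First}
Let $u\in U$, $r\in A$, $s\in\Phi\cap uA$ and $t=1+r-s$. If $t\ne0$ and $t\notin-\Phi$, then $t\in uS$.
\end{prop}

\begin{prop}\label{P:Higher}
Let $\lambda=\theta+p\in\Lambda$ with $\ell(\lambda)\in A$. Let $x,y\in\Delta$ and $k\ge1$ be such that $\kappa=x+y+kp$ has nonnegative integer coordinates. Assume that for every $i$ and every $0<j<k$, either
\begin{enumerate}
\item[(a)] $x_i+jp_i\ge0$, or
\item[(b)] $x_i+jp_i>-1$ and $-(x_i+jp_i)/\theta_i\in\{1,\dots,j-1\}$.
\end{enumerate}
Assume also that
\[\Omega:=\sum_{i\,:\,\kappa_i=0}\lambda_i^{-k}\prod_{j=1}^{k-1}(y_i-j\theta_i)\ne0.\]
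Then, for each $u\in U$, $\ell(x)\in uA$ if and only if $\ell(y)\in uA$.
\end{prop}

Note that (a) holds for all $i$ and $j$ if $x+(k-1)p\in\overline\Delta$.

We realize lines in period coordinates by classical Schiffer variations. Any $v\in H^1(X,\Sigma;\bC)$ is represented by a form $\psi$ with poles in $\Sigma$ and no residues, together with a meromorphic primitive $h$ of $\psi$ near each point of $\Sigma$. Up to a fixed sign, the pairing of $v$ with a closed form $\eta$ on $X-\Sigma$ is $\sum\oint h\eta$. Here and below the sum is over fixed small circles around the points of $\Sigma$.

Let $w$ be the local primitive of $\omega$ that vanishes at a given point of $\Sigma$, and let $2\pi\mu$ be the cone angle there. For small $\tau\in\bC$ put $W=w+\tau h$ on an annulus around the circle. Discard the part of $X$ inside the annulus and glue in a disk with coordinate $W^{1/\mu}$. Doing this at each point of $\Sigma$ gives a holomorphic family $X_\tau$, marked at the centers of the disks. The form $\omega+\tau\psi$ extends over each disk as $dW$, and its relative class is $[\omega]+\tau v$. So the family lies in $\cM$ when $v\in V$.

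\begin{lem}\label{L:Product}
If $\omega'$ is a holomorphic form with class in $V_u$, and $\eta$ is a logarithmic form annihilating $V_u$, then $\omega'\eta/\omega$ annihilates $V$.
\end{lem}
\begin{proof}
Let $v\in V$. By Theorem \ref{T:Background}, $\eta$ extends to a holomorphic family $\eta_\tau$ of logarithmic forms on $X_\tau$ annihilating $V_u$. Write the local primitive of $\omega'$ as $F(w)$, a series in positive powers of $w^{1/\mu}$. Then $\sum\oint F(w)\eta_\tau=0$. Also $\oint F(W)\eta_\tau=0$, because the integrand is holomorphic on the disk. Subtract, divide by $\tau$, and let $\tau\to0$. This gives $\sum\oint h\,\omega'\eta/\omega=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:First}]
Let $x=x(s)$ and choose $y\in\overline\Delta$ with $\ell(y)=t$. If $t\notin uS$, then $\omega_y$ annihilates $V_u$. By Lemma \ref{L:Product}, $\omega_{x+y-\theta}$ annihilates $V$. But $\ell(x+y-\theta)=r$, so by \eqref{E:Nonzero} this form pairs nontrivially with $E_{-r}\subseteq V$.
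\end{proof}

\begin{proof}[Proof of Proposition \ref{P:Higher}]
Suppose that exactly one of $\ell(x),\ell(y)$ lies in $uA$. Let $z_1,z_2,z_3$ be the local coordinates $z,\,1-z,\,1/z$ at the three vertices. Take $\psi=\omega_\lambda$, and let $h$ be the primitive of the form $z_i^{\lambda_i}$ times a power series in $z_i$. Then $v\in E_{\ell(\lambda)}\subseteq V$.

Extend $\omega_y$ to a holomorphic family $\eta_\tau$ of holomorphic forms on $X_\tau$. If $\ell(y)\in uA$, choose it with class in $V_u$. Otherwise choose it to annihilate $V_u$. In both cases $\eta_\tau$ pairs to zero with the constant class $[\omega_x]$. Write its local primitives as $\sum_{\sigma>0}c_\sigma(\tau)W^\sigma$. Integrating by parts and expanding $W^\sigma$ gives
\begin{equation}\label{E:Expansion}
\sum\ \sum_{\sigma>0}\sum_{j\ge0}c_\sigma(\tau)\,\tau^j\binom{\sigma}{j}\oint w^\sigma\Big(\frac hw\Big)^j\omega_x=0.
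\end{equation}
Above vertex $i$, the integrand is $z_i^{\sigma\theta_i+jp_i+x_i}\,dz_i/z_i$ times a power series in $z_i$. So the integral vanishes unless $\sigma\theta_i+jp_i+x_i$ is a nonpositive integer.

This is impossible for $j=0$ and in case (a). In case (b) it forces $\sigma\in\{1,\dots,j-1\}$, and then $\binom\sigma j=0$. Thus all terms with $j<k$ vanish, and the coefficient of $\tau^k$ in \eqref{E:Expansion} involves only the numbers $c_\sigma(0)$.

Now $c_\sigma(0)=0$ unless $\sigma\theta_i\in y_i+\bZ_{\ge0}$. Hence only the vertices with $\kappa_i=0$ contribute, and only through leading terms, with $\sigma=y_i/\theta_i$. The circles above vertex $i$ wind a total of $n$ times around it. Its contribution is therefore $2\pi\sqrt{-1}\,n$ times
\[\pm\frac1{y_i}\binom{y_i/\theta_i}{k}\Big(\frac{\theta_i}{\lambda_i}\Big)^k=\pm\frac{\lambda_i^{-k}}{k!}\prod_{j=1}^{k-1}(y_i-j\theta_i).\]
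The sign is the coefficient of $(dz_i/z_i)^2$ in
\[\omega_x\omega_y(\omega_\lambda/\omega)^k=z^{\kappa_1-2}(1-z)^{\kappa_2-2}\,dz^2.\]
Since $\sum\kappa_i=2$, more than one vertex contributes only when $\kappa$ is a permutation of $(2,0,0)$, and then both signs are positive. So $\Omega=0$, a contradiction.
\end{proof}

\begin{cor}\label{C:Explicit}
Suppose that $\gamma>\frac12$. The following hold, and they remain true if $(a,\alpha)$ and $(b,\beta)$ are exchanged.
\begin{enumerate}
\item If $4\mid n$, $a$ is even and $\beta>\frac16$, then $3\in A$.
\item If $4\mid n$, $b$ is even and $\beta>\frac13$, then $3\in A$.
\item If $n$ is odd and $\beta>\frac14$, then $2\in A$.
\item If $n\equiv2\bmod4$, $c$ is even and $\beta>\frac38$, then $2+\frac n2\in A$.
\end{enumerate}
\end{cor}
\begin{proof}
Let $p=(-2\alpha,1-2\beta,1-2\gamma)$, so that $\ell(\theta+p)=-1$. Let $\xi=(0,1,0)$ in cases (1) and (3), and $\xi=(\frac12,\frac12,0)$ in cases (2) and (4). Let $k=2$ in cases (1) and (2), and $k=3$ otherwise. Put
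\[x=\xi-\tfrac{k+1}2\,p,\qquad y=\xi-\tfrac{k-1}2\,p,\qquad\text{so that }\kappa=2\xi.\]
The bound on $\beta$ says that $x_2>0$. So $x,y\in\Delta$ and $x+(k-1)p\in\overline\Delta$. In case (3), $(\ell(x),\ell(y))=(4,2)$. In the other cases it is $(k+1+\frac n2,\,k-1+\frac n2)$. In every case $\ell(y)$ is a unit.

Vertex $1$ contributes nothing to $\Omega$, because $y_1=(k-1)\alpha$ when $\kappa_1=0$. Vertex $3$ contributes a nonzero term, because $y_3<\gamma$. Hence $\ell(x)/\ell(y)\in A$, which is the claim. We did not use that $a\le b$.
\end{proof}

\section{Cylinders when one angle is $\pi/m$}\label{S:Cylinders}

Some triangles with $a\le 2$ escape the formulas above. For these we use flat geometry, as Ward \cite{Wa} and Larsen--Norton--Zykoski \cite{LNZ} did for certain families with $a=1$. Put $\ha=\pi\alpha$ and $\hb=\pi\beta$.

\begin{lem}\label{L:Cylinders}
Suppose that $P$ is obtuse, $a\in\{1,2\}$ and $a\mid n$. For each integer $j$ with $0<ja<b$ there is a cylinder $C_j$ on $(X,\omega,\Sigma)$ whose modulus, up to a factor independent of $j$, is
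\[\mu_j=\min\left(1,\ \frac{2\sin\hb\,\sin j\ha}{\cos(\hb-j\ha)}\right)=\min\left(1,\ 1-\frac{\cos(\hb+j\ha)}{\cos(\hb-j\ha)}\right).\]
Cylinders whose indices have the same parity are parallel. If $\beta+j\alpha\le\frac12$ or $b\nmid n$, then both boundary components of $C_j$ contain zeros of $\omega$.
\end{lem}
\begin{proof}
Scale $P$ to have sides $\sin\ha$, $\sin\hb$ and $R=\sin(\ha+\hb)$. The $2m_1$ copies of $P$ around a point above vertex $1$ form a plane star. It consists of a regular $m_1$-gon of circumradius $\sin\hb$ with an isosceles \emph{tooth} on each side. The corners of the $m_1$-gon lie above vertex $3$, so they are zeros of $\omega$. The tips of the teeth lie above vertex $2$, and they are zeros unless $b\mid n$. The surface $X$ is a union of $a$ stars.

Put $\phi=j\ha$ and $\phi'=2\hb-\phi$. Rotate $X$ so that some tooth points in direction $\phi$. The same rotation serves for all $j$ of one parity. The $n$ teeth now point in the distinct directions $\phi+\frac{2\pi}n\bZ$. As $a\le2$, these are multiples of $\ha$, so each star is symmetric about its horizontal axis.

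Let $\cT_\psi$ be the tooth in direction $\psi$. With the center of its star at $0$, its \emph{left leg} is
\[\{Re^{i\psi}-te^{i(\psi-\hb)}:0\le t\le\sin\ha\}.\]
This leg is glued, tip to tip, to the right leg of $\cT_{\psi-2\hb}$. That is, it is glued to the mirror image of the left leg of $\cT_{2\hb-\psi}$.

For $\psi\in\{\phi,\phi'\}$, the base of $\cT_\psi$ lies in the closed upper half plane. The left leg and the base meet at the leftmost corner of the tooth. Their horizontal projections have lengths $\sin\ha\cos(\hb-\phi)$ and $2\sin\ha\sin\hb\sin\psi$. A point of the left leg that lies over the base is joined to its mirror image by a vertical segment inside the star, because the $m_1$-gon is convex.

The two such segments with the same parameter $t$, one for $\phi$ and one for $\phi'$, form a closed geodesic of length
\[2R(\sin\phi+\sin\phi')=4R\sin\hb\cos(\hb-\phi).\]
Since $\sin\phi'\ge\sin\phi$, these geodesics fill a band of width
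\[\sin\ha\cdot\min\big(\cos(\hb-\phi),\,2\sin\hb\sin\phi\big).\]
One side of the band contains a corner of the $m_1$-gon. The other contains a corner if $\hb+\phi\le\frac\pi2$, and a tip otherwise.
\end{proof}

\section{Lattice triangles - Proof of Theorem \ref{T:Lattice}}\label{S:Lattice}

The listed triangles are lattice triangles by \cite{Ve,Vo1,Wa,Ho}. It is known that there are no other obtuse lattice triangles that are isosceles \cite[Theorem 1.4]{Ap}, that have $\gamma\ge\frac34$ \cite[Theorem 1.1]{LNZ}, or that have $n\le58$ \cite[Theorem 4.1]{DR}. So suppose throughout this section, in order to derive a contradiction, that $P$ is a lattice triangle with
\[a<b,\qquad\tfrac12<\gamma<\tfrac34,\qquad n\ge59.\]

The image of $V$ in cohomology relative to the zeros of $\omega$ is spanned by $[\omega]$ and $[\overline\omega]$. In particular $A=\{\pm1\}$, and Proposition \ref{P:First} with $r=1$ gives:
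\begin{equation}\label{E:MW}
\text{if $x,y\in\Delta$, $\ell(x)\in U$ and $\ell(x)+\ell(y)=2$, then $x=y$.}
\end{equation}
Put $d=2c-n$ and $q=(2a,2b,d)/n$. Then $q\in\Delta$ and $\ell(q)=2$. Let $\bb_1,\bb_2,\bb_3$ be the standard basis of $\bR^3$.

\begin{lem}\label{L:Families}
One of the following holds:
\begin{enumerate}
\item $a\in\{1,2,4\}$ and $a\mid n$;
\item $d=2$ and $4\mid n$;
\item $d<2a$ and $q_3=1/m_3$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $(i,l)=(1,3)$ if $2a\le d$, and $(i,l)=(3,1)$ otherwise. Then $q_i$ is the smallest coordinate of $q$. It is a multiple of $1/m_i$. If $q_i=1/m_i$, then $i=3$ and (3) holds. So assume that $q_i>1/m_i$, and let
\[F=\{s\in U:\{s\theta_i\}=1/m_i\},\qquad|F|=\varphi(n)/\varphi(m_i)\ge\varphi(g_i).\]

Let $s\in F$. Suppose that $-s\in\Phi$, and let $x=x(-s)$. Then $x_2+x_l=1/m_i<q_i$, so $q+\bb_i-x\in\Delta$. By \eqref{E:MW}, $x_2+x_l=(q_2+q_l)/2\ge q_i$, which is absurd. Hence $s\in\Phi$.

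Now let $x=x(s)$. If $x_2<q_2$ or $x_l<q_l$, then $q+\bb_l-x$ or $q+\bb_2-x$ lies in $\Delta$. In that case \eqref{E:MW} gives $2s=2$ and $q_i=2/m_i$. Call $s$ \emph{critical} if instead $x_2\ge q_2$ and $x_l\ge q_l$.

\begin{sublem}
At most one element of $F$ is critical. If one is, then $\gcd(a,b)>1$ and $g_i\ge3$. If moreover $i=3$, then $g_3\ge5$.
\end{sublem}
\begin{proof}
Let $s$ be critical. Put $p=\bb_i-q$ and $y=2q-x$. Then $x+p\in\overline\Delta$. Also $y\in\Delta$, since $(x_2-q_2)+(x_l-q_l)=q_i-x_i<q_i$. Finally $y\ne x$, since $y_i>q_i>x_i$. So $\Omega=0$ in Proposition \ref{P:Higher} with $k=2$ and $\kappa=2\bb_i$.

Let $D=\gcd(a,b)$ and $(L_1,L_2,L_3)=(a,b,a+b)/D$. The $L_j$ are pairwise coprime, $D$ is coprime to $n$, and $|\lambda_j|=DL_j/n$ for $j\in\{2,l\}$. Thus $\Omega=0$ says that
\[n(y_2-\theta_2)=tL_2^2,\qquad n(y_l-\theta_l)=-tL_l^2\]
for some integer $t$. Since $L_2\ne L_l$, the value $y_i=2q_i-1/m_i$ determines $t$, and hence $s$.

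If $t=0$, then $x=2q-\theta=(3\alpha,3\beta,3\gamma-2)$. For $i=1$ this contradicts $x_1<q_1$. For $i=3$ it gives $x_3=q_3-\alpha-\beta<0$. So $t\ne0$. Since $0<y_2\le2\beta$, we have $|t|L_2\le D$. In particular $D\geq L_2>1$.

Modulo $n$, the vector $n(y-\theta)$ is a multiple of $(L_1,L_2,-L_3)$. Cross-multiplying coordinates $2$ and $l$ gives $n\mid tL_1L_2L_3$. As $\gcd(n,L_i)=g_i$, we get
\[m_i\le|t|L_2L_l\le DL_l.\]
The right side is $a+b<n/2$ if $i=1$, and $a<n/4$ if $i=3$.
\end{proof}

Suppose that there is a critical element. Then $|F|\ge2$, so there is also a noncritical one, and $q_i=2/m_i$. If $i=1$, this means $a\mid n$, contradicting $\gcd(a,b)>1$. If $i=3$, it makes $m_3$ even. With $g_3\ge5$, this gives $|F|\ge4$. But $F$ has one critical element and at most two solutions of $2s=2$.

Therefore $F\subseteq\{1,1+\frac n2\}$ and $q_i=2/m_i$. If $i=1$, then $a\mid n$, and $F$ consists of the units congruent to $1$ modulo $n/a$. If an odd prime $\rho$ divided $a$, one of $1\pm n/\rho$ would lie in $F$. If $8$ divided $a$, then $1+n/4$ would. So (1) holds.

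If $i=3$, then $1\notin F$, so $F=\{1+\frac n2\}$. This forces $4\mid n$, $c$ odd and $\varphi(g_3)=1$. So $g_3=1$ and (2) holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Lattice}]
We exclude the three cases of Lemma \ref{L:Families}.

\emph{Case (1).} We have $\beta>\frac14-\alpha$. If $a=4$, then $\beta>\frac16$, contradicting Corollary \ref{C:Explicit} (1). If $a\le2$, then $\alpha\le\frac1{30}$ and $\beta>3\alpha$, so Lemma \ref{L:Cylinders} provides $C_1$ and $C_3$. They remain maximal cylinders when marked points are forgotten: if $\beta+3\alpha>\frac12$, then $\frac25<\beta<\frac12$, and so $b\nmid n$. Parallel cylinders on a Veech surface have commensurable moduli \cite{Ve}, so $\mu_1/\mu_3\in\bQ$.

Let $t\in(0,\frac12)$ be rational with denominator $k$. Then $2\sin\pi t$ is a root of unity times $1-\exp(2\pi it)$. So any extension of a normalized $p$-adic valuation of $\bQ$ takes the value $0$ or $1/\varphi(k)\le\frac12$ on it. The valuations of $2\cos\pi t$ also lie in $[0,\frac12]$.

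If $\beta+3\alpha>\frac12$, then $\mu_3=1$ and $\cos(\hb+\ha)/\cos(\hb-\ha)$ is rational. Its valuations lie in $[-\frac12,\frac12]$, so it equals $1$, which is absurd. If $\beta+3\alpha\leq\frac12$, then
\[\frac{\mu_3}{\mu_1}=\frac{\sin3\ha}{\sin\ha}\cdot\frac{\cos(\hb-\ha)}{\cos(\hb-3\ha)}.\]
The denominators of $\alpha$ and $3\alpha$ are at least $10$, so the valuations of this number lie in $[-\frac34,\frac34]$. Hence $\mu_3=\mu_1$. But $\sin\phi/\cos(\hb-\phi)=(\cos\hb\cot\phi+\sin\hb)^{-1}$ is strictly increasing on $(0,\hb)$.

\emph{Case (2).} Here $\alpha+\beta=\frac12-\frac1n$, and one of $a,b$ is even. Since $\beta>\frac16$, Corollary \ref{C:Explicit} (1) shows that it is $b$. Parts (1) and (2) of that corollary then give $\alpha\le\frac16$ and $\beta\le\frac13$. So $\theta=(\frac16,\frac13,\frac12)+\delta$ with $|\delta_i|\le\frac1n$ for all $i$.

Let $\rho\geq5$ be the least prime not dividing $6n$. We claim that $\rho+1<\frac n6-1$. This is clear if $\rho\le7$. Otherwise $n$ is divisible by $20$ and by a prime in $(\rho/2,\rho)$, so $n>10\rho$. Choose $s=\pm\rho$ congruent to $1$ modulo $6$. The two distinct points $\theta\pm(s-1)\delta$ lie in $\Delta$ and have residues $s$ and $2-s$. This contradicts \eqref{E:MW}.

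\emph{Case (3).} Here $m_3$ is odd and $g_3=d$. If $d=1$, then $n$ is odd and $4b>n-1$. So $\beta>\frac14$, contradicting Corollary \ref{C:Explicit} (3).

If $d>1$, choose a unit $s\equiv2\bmod m_3$ with $s\notin\{2,-1\}$. To see that one exists, note that $s=2$ requires $n$ odd, and then there are at least $\varphi(d)\ge2$ candidates. Likewise $s=-1$ requires $m_3=3$, and then there are $\varphi(n)/2\ge3$ candidates.

Suppose that $s\in\Phi$. Then $t=2-s$ is nonzero and $t\gamma\in\bZ$, so $t/s\in S$ by Proposition \ref{P:First}. The points above vertex $3$ are zeros of $\omega$. So $E_{t/s}$ gives a nonzero purely relative tangent vector to the orbit of the Veech surface $(X,\omega)$, which is impossible.

Suppose finally that $-s\in\Phi$, and let $x=x(-s)$. Then $x_1+x_2=q_3<2\alpha$, so $2\theta-x\in\Delta$. By \eqref{E:MW}, $x=\theta$ and $s=-1$, a contradiction.
\end{proof}

\section{A lower bound on the rank}\label{S:Growth}

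In this section and the next we consider a sequence of ordinary triangles with $n\to\infty$, and we pass to subsequences freely. Asymptotic notation refers to this sequence. The letter $\eps$ denotes a positive constant, which may decrease from one occurrence to the next. The main result of this section is the following.

\begin{prop}\label{P:Large}
$|A|=n^{1-o(1)}$.
\end{prop}

\subsection{Notation}

Let $\Gamma_0=2\bZ/n$ and $\Gamma=1+\Gamma_0$. Both have $N$ elements, and $U\subseteq\Gamma$. We view a residue $\ell$ as the point $\ell\theta$ of the torus $\{x\in(\bR/\bZ)^3:\sum x_i=0\}$ and set
\[\|\ell\|=\max_i\mathrm{dist}(\ell\theta_i,\bZ).\]
If $\ell$ has order $k>1$, then $\|\ell\|\ge1/k$. Call $P$ \emph{special} if two of its angles differ by $\pi/2$. Let $\|\ell\|_*=\|2\ell\|$ if $P$ is special, and $\|\ell\|_*=\|\ell\|$ otherwise.

Both $n/\varphi(n)$ and the number of divisors of $n$ are $n^{o(1)}$. So inclusion--exclusion gives the following fact, which we call \emph{the sieve}. If $\gcd(s,u,n)=1$, then any $J$ consecutive terms of the progression $s+ju$ include at least $Jn^{-o(1)}-n^{o(1)}$ units. For example, if $\gcd(j,m_i)=1$, then an arc of relative length $\sigma$ on the circle $\{x_i=j/m_i\}$ contains at least $\sigma g_in^{-o(1)}-n^{o(1)}$ units.

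The preimage of $\Gamma_0\theta$ in the plane $\sum x_i=0$ is a lattice of covolume $\asymp1/n$. Fix a reduced basis, with lengths $\nu_1\le\nu_2$, so that $\nu_1\nu_2\asymp1/n$. Its residues $u_1,u_2$ generate $\Gamma_0$. We may assume that we are either in the \emph{planar case}, $\nu_2\le n^{-\eps}$, or in the \emph{linear case}, $\nu_1=n^{-1+o(1)}$. Special triangles are in the linear case, since for them $\Gamma_0$ lies on a circle $\{x_i=x_j\}$.

For $e\in\Gamma_0$ let
\[D(e)=\{s\in U\cap\Phi:s+e\in-\Phi\}.\]
Suppose that $1+e\in A$. Proposition \ref{P:First}, with $r=-1-e$ and $u=s$, shows that
\begin{equation}\label{E:Zone}
1+e/s\in A\ \text{ for all }s\in D(e),\qquad\text{so}\quad|A|\ge\frac{|D(e)|}{\gcd(e,n)}.
\end{equation}
This always applies to $e=-2$.

\subsection{Angles with small denominator}

\begin{lem}\label{L:Boundary}
If $2\gamma-1=1/m_3$ and $\alpha<\frac1{24}$, then $|A|\ge g_3n^{-o(1)}-n^{o(1)}$.
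\end{lem}
\begin{proof}
Note that $m_3\ge3$. Consider the $x\in\Lambda$ with $x_3=1/m_3$, $\frac12<x_1<\frac23$ and $s=\ell(x)\in U$. Let $p=(-2\alpha,1-2\beta,-1/m_3)$ and $y=(1,1,0)-x-2p$. Then $x\in\Delta$ and $x+p\in\overline\Delta$. Also
\[y=(1-x_1+4\alpha,\ x_1-4\alpha-1/m_3,\ 1/m_3)\in\Delta.\]
Since $y_3\ne\gamma$, Proposition \ref{P:Higher} with $k=2$ gives $4/s-1\in A$. Now apply the sieve.
\end{proof}

\begin{lem}\label{L:SmallDenominator}
If some $m_i$ is $n^{o(1)}$, then $|A|=n^{1-o(1)}$.
\end{lem}
\begin{proof}
Put $m=m_i$. As $P$ is not right, $m\ge3$. On the circle $\{x_i=j/m\}$, with $0<j<m$, the set $\Phi$ fills an arc of length $1-j/m$, and $-\Phi$ fills the complementary arc. Subtracting $2$ carries the circle $\{x_i=1/m\}$ to a circle $\{x_i=j/m\}$ with $0\le j<m$ and $j\ne1$. If $j\ge2$, then $D(-2)$ contains all units in an arc of length $\frac1{2m}$, and \eqref{E:Zone} applies.

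If $j=0$, then $i=3$, $m$ is odd and $2\gamma-1=1/m$. By Lemma \ref{L:Boundary} we may assume that $\alpha\ge\frac1{24}$. If $x_3=2/m$ and $\max(0,2\alpha-\frac1m)<x_1<2\alpha$, then $x$ and $2\theta-x$ both have positive coordinates. So $D(-2)$ again contains all units in an arc of length $n^{-o(1)}$.
\end{proof}

For the rest of this section we assume that $m_i\ge n^\eps$ for all $i$.

\subsection{Counting units}

\begin{lem}\label{L:Zone}
Let $e\in\Gamma_0$. Suppose that we are in the linear case, or that $\|e\|_*=n^{-o(1)}$. Then $|D(e)|\ge\|e\|_*\,n^{1-o(1)}-n^{o(1)}$.
\end{lem}
\begin{proof}
Consider the planar case first. The numbers $\{-e\theta_i\}$ sum to $1$ or $2$. If they sum to $1$, add $1$ to the smallest. We obtain $\sigma\equiv-e\theta$ with $\sum\sigma_i=2$ and $\sigma_i\ge\|e\|/2$ for all $i$. If $x\in\Lambda$ has unit residue and $0<x_i<\sigma_i$ for all $i$, then $\ell(x)\in D(e)$. This region contains a disk about $\sigma/2$ of radius $\gg\|e\|=n^{-o(1)}$.

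Take $s\in\Gamma$ within $O(\nu_2)$ of the center, and consider the points $s+j_2u_2+j_1u_1$ in the disk. Sieve in $j_2$ to make $s+j_2u_2$ coprime to $\gcd(u_1,n)$, and then sieve in $j_1$. This gives $n^{-o(1)}/(\nu_1\nu_2)=n^{1-o(1)}$ units.

Now consider the linear case. The first basis vector is $v/M$, where $v$ is a primitive integer vector with coordinate sum zero and $M$ is the order of $u_1$. We have $|v|=n^{o(1)}$ and $M=n^{1-o(1)}$. No $v_i$ is zero, since otherwise $m_i\le\gcd(u_1,n)=n^{o(1)}$.

The function $\chi(x)=3-2\sum\{x_i\}$ is $1$ on $\Phi$ and $-1$ on $-\Phi$. For $t\in\bR/\bZ$ put
\[f_\pm(t)=\chi(\pm\theta+tv)-\chi(\pm\theta+e\theta+tv).\]
This step function has $O(|v|)$ jumps, has mean zero, and takes values in $\{0,\pm2\}$ away from the jumps. So for every $k$ it equals $2$ on an interval of length $\gg|\hat f_\pm(k)|/|v|$. The residue $\pm1+ju_1$ sits at $t=j/M$. By the sieve, it suffices to find a Fourier coefficient of size at least $\|e\|_*n^{-o(1)}$.

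Write $\ee(t)=\exp(2\pi it)$. The Fourier series of the fractional part gives, for $k\ge1$,
\[|\hat f_\pm(k)|=\frac1{\pi k}\Big|\sum_{v_i\mid k}v_i\,\ee\Big(\pm\frac k{v_i}\theta_i\Big)\Big(1-\ee\Big(\frac k{v_i}e\theta_i\Big)\Big)\Big|.\]
Let $\delta_i=1-\ee(e\theta_i)$, and let $|v_i|\le|v_j|$ be the two smallest absolute values of coordinates of $v$. Note that $\max(|\delta_i|,|\delta_j|)\gg\|e\|$.

If $|v_i|<|v_j|$, then $\pi|\hat f_+(|v_i|)|=|\delta_i|$ and $\pi|\hat f_+(|v_j|)|\ge|\delta_j|-|\delta_i|$. One of these is $\gg\|e\|$.

Otherwise $v_i=v_j=\pm1$. Then $u_1(\theta_i-\theta_j)\in\bZ$, so the nonzero number $\theta_i-\theta_j$ has denominator $n^{o(1)}$. We have
\[\pi|\hat f_\pm(1)|=|\ee(\pm\theta_i)\delta_i+\ee(\pm\theta_j)\delta_j|.\]
These two linear forms in $(\delta_i,\delta_j)$ have determinant of modulus $2|\sin2\pi(\theta_i-\theta_j)|$. So one of them has size at least $\|e\|n^{-o(1)}$, unless $\theta_i-\theta_j=\pm\frac12$. In that case $P$ is special, and the formula gives $\pi|\hat f_+(2)|=2|1-\ee(2e\theta_i)|\gg\|e\|_*$.
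\end{proof}

\subsection{Finding a residue far from $1$}

\begin{lem}\label{L:Far}
There is $r\in A$ with $\|r-1\|_*=n^{-o(1)}$.
\end{lem}
\begin{proof}
Suppose instead that $\|r-1\|_*\le n^{-\eps}$ for all $r\in A$. Since $-1\in A$, we have $\|2\|_*\le n^{-\eps}$. It follows that $\|4r\|\le n^{-\eps}$ for all $r\in A$.

\begin{sublem}
$A=H$, and $|H|$ is bounded.
\end{sublem}
\begin{proof}
Let $b'$ be $4a$ or $4b$. Form the matrix, indexed by $h,h'\in H$, of least absolute residues of $hh'b'$ modulo $n$. Its entries are at most $n^{1-\eps}$ in size. It is congruent modulo $n$ to an integer matrix of rank at most one, so its $k\times k$ minors are divisible by $n^{k-1}$. For fixed $k>1/\eps$ and large $n$, they vanish.

The rows therefore generate a lattice of rank less than $k$. The group $H$ acts on this lattice by permuting coordinates, and it permutes the rows transitively. Finite subgroups of $\mathrm{GL}(k,\bZ)$ have bounded order, so $|Hb'|$ is bounded. The map $h\mapsto(4ha,4hb)$ is at most four-to-one, so $|H|$ is bounded.

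When $n$ is even, the involution $T^{n/2}$ persists on $\cM$, so $S\subseteq\Gamma$. Hence if $r\in A$ is not a unit, some odd prime $\rho$ divides $r$ and $n$. The units congruent to $1$ modulo $n/\rho$ fix $r$, so they lie in $H$ by \eqref{E:Stabilizer}. There are at least $\rho-1\ge2$ of them, so $\rho$ is bounded. But any such $h\ne1$ has $\|h-1\|_*\ge1/\rho$, contrary to our assumption.
\end{proof}

Let $m=n^{1-o(1)}$ divide $n$, and let $j,j'$ be positive integers of size $n^{o(1)}$. Raising to the power $|H|$ shows that
\begin{equation}\label{E:Height}
\text{if $r\in A$ and $rj\equiv j'\bmod m$, then $j=j'$.}
\end{equation}
In particular, none of the conclusions of Corollary \ref{C:Explicit} can hold.

\begin{sublem}
$\|2\|_*=n^{-1+o(1)}$.
\end{sublem}
\begin{proof}
In the linear case this follows from Lemma \ref{L:Zone} and \eqref{E:Zone}, as $|A|$ is bounded. We show that the planar case does not occur. There $\rho:=\|2\|$ satisfies $n^{-1+\eps}\le\nu_1\ll\rho\le n^{-\eps}$. Let $p$ be the short vector congruent to $-2\theta$, and choose $i$ with $p_i\le-\rho/2$.

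If $p_i=-1/m_i$, then $i=3$ and $2\gamma-1=1/m_3$. Also $\alpha\to0$ and $g_3=n|p_3|\ge n^\eps$. This contradicts Lemma \ref{L:Boundary}.

So $m_i|p_i|\ge2$. At least $m_i|p_i|n^{-o(1)}$ integers in $[1,m_i|p_i|)$ are coprime to $m_i$: use the sieve if the interval is long, and the integer $1$ if it is not. So at least $\rho n^{1-o(1)}$ units satisfy $0<\{s\theta_i\}<|p_i|$. The number of $s\in\Gamma$ with $\|s\|\le3\rho$ is
\[O(\rho/\nu_1+\rho^2n)=O(\rho n^{1-\eps}).\]
For each of the remaining units, the other two coordinates are farther than $2\rho$ from $\bZ$. Such a unit lies in $\Phi$, and adding $p$ moves only its $i$th coordinate across an integer, so it lies in $D(-2)$. This contradicts \eqref{E:Zone}.
\end{proof}

\begin{sublem}
$P$ is special.
\end{sublem}
\begin{proof}
Suppose not. Then $\theta=\xi_0-p/2$, where $\xi_0$ is $(0,0,1)$ or $(0,\frac12,\frac12)$ and $|p|=n^{-1+o(1)}$. No $p_i$ is zero, so $m_i=n^{1-o(1)}$ for all $i$. Let $v$ be the primitive integer vector in the direction of $p$. Then $|v|=n^{o(1)}$. The points of $\Gamma$ are equally spaced on the circle $\cL=\xi_0+\bR v$ in the torus, and $\cL$ contains exactly two $2$-torsion points.

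We claim that if $v_i<0$, then each of the $|v_i|$ points $\xi\in\cL$ with $\xi_i=0$ is $2$-torsion. Suppose that $\xi$ is not. It has order at most $2|v_i|$. So $2\xi$, and the other two coordinates of $\xi$, are at distance $n^{-o(1)}$ from $0$. By the sieve there is $x\in\Delta$ within $n^{-1+o(1)}$ of $\xi$ such that $s=\ell(x)$ is a unit.

Either $p_i=-2\theta_i$, or $i=3$ and $p_3=1-2\gamma$. If $p_i=-2\theta_i$ and $x_i/\theta_i$ is an integer, let $k=x_i/\theta_i$. Otherwise let $k$ be least such that $x_i+kp_i<0$. Let $\kappa$ have $i$th coordinate $0$ and the others $1$, and put $y=\kappa-x-kp$. Then $y\in\Delta$ is within $n^{-1+o(1)}$ of $-\xi$, so $y\ne x$.

Condition (a) or (b) of Proposition \ref{P:Higher} holds for every $j<k$. Moreover $y_i/\theta_i$ is either equal to $k$ or not an integer, so $\Omega\ne0$. Hence $r=\ell(y)/s$ lies in $A-\{1\}$. We have $r\cdot m_ix_i\equiv m_iy_i\bmod m_i$, so \eqref{E:Height} gives $r\equiv1\bmod m_i$. Then $\|r-1\|\ge1/g_i=n^{-o(1)}$, contrary to our assumption. This proves the claim.

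Suppose that $\xi_0=(0,0,1)$. Then $v_2<v_1<0$, so $v=(-1,-2,3)$ and $b=2a$. The point $x=(1,2,n-3)/n$ has the unit residue $s=1/a$, and $2\theta-x\in\Delta$. Proposition \ref{P:First} gives $(2-s)/s=2a-1\in A$, so $a=1$ by \eqref{E:Height}. Since $P$ is ordinary, $n$ is odd. Then $\frac{n+1}2$ and $\frac{n+3}2$ lie in $\Phi$ and sum to $2$. So their ratio $3$ lies in $A$, a contradiction.

Suppose that $\xi_0=(0,\frac12,\frac12)$. Then $v_1\in\{-1,-2\}$ and $v_2>v_3\neq0$, which forces $v_3<0$. The point $\xi_0$ is not on $\{x_3=0\}$, so the claim gives $v_3=-1$. If $v_1=-1$, then $\gamma-\alpha=\frac12$ and $P$ is special. So $v=(-2,3,-1)$, that is, $a=2c-n$. In particular $c$ is a unit.

If $a=1$, then $n$ is odd. If $a=2$, then $4\mid n$. Both are excluded by Corollary \ref{C:Explicit}. If $a\ge3$, the points
\[(2,\,n-3,\,1)/n\qquad\text{and}\qquad(2a-2,\,n-3a+3,\,a-1)/n\]
of $\Delta$ have residues $1/c$ and $(a-1)/c$, which sum to $2$. So $a-1\in A$, contradicting \eqref{E:Height}.
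\end{proof}

\begin{sublem}\label{SL:Special}
$P$ is not special.
\end{sublem}
\begin{proof}
Suppose that it is. Then $n$ is even, and the coordinates of $\theta$ are $\phi$, $\phi+\frac12$ and $\frac12-2\phi$ for some $\phi\in(0,\frac14)$. An odd residue $s$ lies in $\Phi$ if and only if $\sin4\pi s\phi>0$. Since $\|4\|=n^{-1+o(1)}$, we have $a=n^{o(1)}$, and $\alpha$ is $\phi$ or $\frac12-2\phi$.

Suppose that $\alpha=\phi$. Then $P=(a,N-2a,N+a)$ and $\gcd(a,N)=1$. Take a unit $s$ with $sa\equiv1\bmod N$. Both $s$ and $2-s$ lie in $\Phi$, and $(2-s)/s\equiv2a-1\bmod N$. So $a=1$ by Proposition \ref{P:First} and \eqref{E:Height}. This is excluded by Corollary \ref{C:Explicit} (2) if $N$ is even, and by Corollary \ref{C:Explicit} (4) if $N$ is odd.

Suppose that $\alpha=\frac12-2\phi$. Then $P=(a,b,3b+a)$ and $n=2a+4b$, so $g_1\mid4$. An odd $s$ lies in $\Phi$ if and only if $\sin2\pi s\alpha>0$. Take a unit $s$ with $\{s\alpha\}=1/m_1$. Both $s$ and $2-s$ lie in $\Phi$, and $(2-s)/s\equiv2a/g_1-1\bmod m_1$. So $a=g_1$. If $a$ is even, then $4\mid n$, and Corollary \ref{C:Explicit} (1) applies. Hence $a=1$.

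For $0<j<b$, put $l=\frac n2-b+j$. The cylinder $C_j$ of Lemma \ref{L:Cylinders} has
\[\mu_j=2\sin\hb\,\big(\sin\hb-\cos\hb\,\cot(\pi l/n)\big).\]
By the sieve, the number of $j$ for which $l$ is a unit tends to infinity. These $j$ have the same parity, so the cylinders are parallel. The numbers $\cot(\pi l/n)$, for $0<l<n/2$ coprime to $n$, are linearly independent over $\bQ$ \cite{Ok}. So the $\bQ$-span of the moduli has unbounded dimension.

On the other hand, make these cylinders horizontal. The horocycle orbit closure contains a horizontally periodic surface on which they persist with the same moduli. It therefore contains a torus whose dimension is at least that of this $\bQ$-span (see \cite{SW} and \cite[Sections 3--4]{Wr2}). This is impossible, since $\dim V\le|A|+g_1+g_2+g_3$ and each $g_i$ is at most $2$.
\end{proof}

The last two sublemmas contradict each other.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:Large}]
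By Lemma \ref{L:Zone} and \eqref{E:Zone}, it suffices to find $e\in A-1$ with $\|e\|_*=n^{-o(1)}$ and $\gcd(e,n)=n^{o(1)}$. If $\|2\|_*=n^{-o(1)}$, take $e=-2$.

Otherwise let $r$ be as in Lemma \ref{L:Far}. Then $\|{\pm r-1}\|_*=n^{-o(1)}$ for both signs, and $\gcd(r-1,n)\gcd(r+1,n)\le2n$. So one of $\pm r-1$, say $e_0$, generates a subgroup $G$ of order at least $\sqrt{n/2}$. By Lemma \ref{L:Zone} and \eqref{E:Zone} for $e_0$, a proportion $n^{-o(1)}$ of the $g\in G$ satisfy $1+g\in A$. For these $g$, the residue $e=-2-g$ lies in $A-1$.

For each divisor $k$ of $n$, the proportion of $g\in G$ with $k\mid2+g$ is at most $2/k$. So the proportion with $\gcd(2+g,n)>K$ is at most $n^{o(1)}/K$. Some coordinate of $2G\theta$ takes $\gg n^{1/4}$ equally spaced values. So the proportion with $\|2+g\|_*<1/K$ is $O(1/K+n^{-1/4})$. For a suitable $K=n^{o(1)}$, some $g$ with $1+g\in A$ avoids both conditions.
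\end{proof}

\section{Dense orbits and counting - Proof of Theorems \ref{T:Dense} and \ref{T:Counting}}\label{S:Dense}

We keep the sequence and the notation of Section \ref{S:Growth}, but we no longer assume that the $m_i$ are large.

\begin{prop}\label{P:All}
For large $n$, $S=\Gamma-\{0\}$.
\end{prop}
\begin{proof}
Call a set \emph{negligible} if it has $O(n^{1-\eps})$ elements.

\begin{sublem}
There is $e\in\Gamma_0$ with $1+e\in A\cap\Phi$, $\|e\|\le n^{-\eps}$ and $\gcd(e,n)=n^{o(1)}$.
\end{sublem}
\begin{proof}
In the linear case let $u=u_1$. In the planar case use the sieve to find a generator $u=u_2+ju_1$ of $\Gamma_0$ with $j=n^{o(1)}$. In both cases $\|u\|\le n^{-\eps}$ and $\gcd(u,n)=n^{o(1)}$. If $\beta\le n^{-\eps/2}$, replace $u$ by $2$. Choose the sign of $u$ so that the short vector congruent to $u\theta$ has nonnegative first coordinate. Then $1+ju\in\Phi$ for all positive $j$ of size $n^{o(1)}$.

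By Proposition \ref{P:Large} and the pigeonhole principle, there are $r,s\in A\cap\Phi$ with $r-s=ju$ for such a $j$. By Proposition \ref{P:First}, $e=ju$ works.
\end{proof}

Let $G$ be the subgroup generated by $e$. Its index $Q$ in $\bZ/n$ is $n^{o(1)}$.

\begin{sublem}
For each coset $C$ of $G$, either $C\cap A$ or $C\setminus A$ is negligible.
\end{sublem}
\begin{proof}
Consider a run $\ell,\ell+e,\dots,\ell'$ of elements of $A$ with $\ell-e\notin A$ and $\ell'+e\notin A$. Apply Proposition \ref{P:First} with $s=1+e$, first to $r=\ell$ and then to $r=-\ell'$. It shows that $\ell-e\notin\Phi$ and $\ell'+e\notin-\Phi$. So the extended run lies neither in $\Phi$ nor in $-\Phi$. Hence some element $k$ of the run satisfies
\[0<\mathrm{dist}(k\theta_i,\bZ)\le\|e\|\]
for some $i$. At most $6n\|e\|$ residues have this property, so $|A\setminus(A+e)|\le6n\|e\|$.

By \eqref{E:Stabilizer}, the same bound holds with $e$ replaced by any element of $He$. This is a symmetric generating set of $G$ of size at least $|H|/Q=n^{1-o(1)}$. A connected $k$-regular graph on $|G|$ vertices has diameter at most $3|G|/k$. So every $g\in G$ is a sum of $n^{o(1)}$ elements of $He$, and $A\setminus(A+g)$ is negligible, uniformly in $g$. The average over $g\in G$ of its size is $\sum_C|C\cap A|\,|C\setminus A|/|G|$. The claim follows.
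\end{proof}

Call a coset $C$ \emph{full} if $C\setminus A$ is negligible. Full cosets exist, and $C$ is full if and only if $-C$ is. At most one $m_i$ divides $Q$, since $m_im_j\ge n$ for $i\neq j$. If one does, call it $m$, and call the cosets consisting of multiples of $m$ \emph{degenerate}. These are not full.

Every nondegenerate coset $C$ has $|C\cap\Phi|=n^{1-o(1)}$. To see this, note that if $m_i\nmid Q$, then $\{\ell\theta_i\}$ takes at least $1/\|e\|$ equally spaced values on $C$, so its mean is $\frac12+O(\|e\|)$. If $m_i\mid Q$, it is a nonzero constant, at most $1-1/Q$. So all but a proportion $O(\|e\|)$ of $C$ is absolute, and the mean of $\sum_i\{\ell\theta_i\}$ is at most $2-\frac1{2Q}+O(\|e\|)$. This sum is $1$ on $\Phi$ and $2$ on $-\Phi$, which proves the assertion.

Let $C,C'$ be full and let $t\in1+C-C'$. By the previous paragraph there is $s\in C'\cap\Phi\cap A$ with $r=t-1+s\in A$. Proposition \ref{P:First} gives:
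\begin{equation}\label{E:Cosets}
\text{every nonzero $t\in1+C-C'$ outside $-\Phi$ lies in $S$.}
\end{equation}
In particular $1+C-C'$ is full or degenerate. So $\pm1+G$ are full. Moreover, if $C$ is full, then each of $C\pm2$ is full or degenerate.

\begin{sublem}
If $C$ is full and $C-2$ is degenerate, then $C-4$ is full.
\end{sublem}
\begin{proof}
Let $m=m_i$ and $\rho=\{2\theta_i\}\in[\frac1m,1-\frac1m]$. Each coset of $G$ is equally spaced on a circle where $x_i$ is constant. For $C$, this constant is $\rho$.

Since $-1+G$ is full, there is $\lambda=\theta+p\in\Lambda$ with $\ell(\lambda)\in A\cap(-1+G)$, with $p_i=-\rho$, and with the other coordinates of $p$ within $\frac1{10m}$ of $\frac\rho2$. Since $C$ is full, there are $n^{1-o(1)}$ points $x\in\Delta$ with $\ell(x)\in A\cap C$ whose coordinates other than $x_i$ are within $\frac1{10m}$ of $\frac{1-\rho}2$.

Let $\kappa$ have $i$th coordinate $0$ and the others $1$, and put $y=\kappa-x-2p$. Then $x+p\in\overline\Delta$, $y\in\Delta$ and $y_i=\rho\ne\theta_i$. Proposition \ref{P:Higher} with $k=2$ gives $\ell(y)\in A\cap(4-C)$. So $4-C$ is full.
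\end{proof}

Stepping through $\Gamma$ by $-2$, we find that all its nondegenerate cosets are full. Let $t\in\Gamma-\{0\}$. Replacing $t$ by $-t$, we may assume that $t\notin-\Phi$. If $\Gamma$ contains a degenerate coset, then $m$ is odd, $m\geq3$, and $\Gamma$ meets every class modulo $m$. So in all cases there is a coset $C'\subseteq\Gamma$ such that $C'$ and $C=C'+t-1$ are both nondegenerate. Now \eqref{E:Cosets} gives $t\in S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Dense}]
If the theorem fails, there is a sequence of counterexamples with $n\to\infty$. By Proposition \ref{P:All}, it suffices to show that $Y$ has dense orbit whenever $n$ is large and $S=\Gamma-\{0\}$.

If $n$ is even, then $V$ is the entire $(-1)$-eigenspace of $T^{n/2}$. This is the space of period coordinates of $\cQ_P$, so the orbit closure of $Y$ is $\cQ_P$.

Let $n$ be odd, and suppose that $V\ne H^1(X,\Sigma;\bC)$. The annihilator of $V$ consists of $T$-invariant classes. So it contains a nonzero linear combination $\eta$ of $dz/z$ and $dz/(1-z)$.

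Let $x\in\Delta-\{\theta\}$ and $f=\omega_x/\omega$. By Lemma \ref{L:Product}, $f\eta$ annihilates $V$. It is an eigenform with eigenvalue other than $1$, so it is exact. Thus $f\eta=d(fR)$ for a rational function $R(z)$ with poles only at the vertices. A pole of $R$ of order $j\ge1$ at vertex $i$ would give $\eta$ a pole of order $j+1$, because $x_i-\theta_i\ne j$. So $R$ is constant and $\eta$ is proportional to $df/f$. That is, $x-\theta$ is proportional to the vector of residues of $\eta$.

Hence $\Delta$ is an arithmetic progression $x_0+jp$, $0\le j<g$, where $g\geq2$ is the genus of $X$. The canonical map of $X$ is then the function $f_0=\omega_{x_0+p}/\omega_{x_0}$ followed by the rational normal curve of degree $g-1$. So
\[2=\deg f_0=n\max_i|p_i|.\]
Up to order and sign, $np$ is $(1,1,-2)$ or $(2,-2,0)$. It is congruent modulo $n$ to $\ell\cdot(a,b,c)$ for some $\ell$, which must be a unit because $n$ is odd. So two of $a,b,c$ are equal, or one is divisible by $n$. Neither is possible.
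\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Counting}]
Let $N_Y(L)$ count the cylinders on $Y$ of circumference at most $L$. By \cite[Theorem 2.12]{EMM}, its weak asymptotics are given by the Siegel--Veech constant of the orbit closure of $Y$. So Theorem \ref{T:Dense} gives
\[N_Y(L)\wsim c_{cyl}(\cQ_P)\,\frac{\pi L^2}{\mathrm{area}(Y)}.\]
The surface $Y$ covers the double of $P$ with degree $N$. Hence $\mathrm{area}(Y)=2N\,\mathrm{area}(P)$, and $N_Y(L)/N_P(L)\to2N$ by \cite[Lemma 8.6]{Ap}.
\end{proof}

\end{document}
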